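\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amssymb,mathtools,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Levi-Flat Area-Minimizing Hypersurfaces]
{Jordan Norms and the Classification of Levi-Flat Area-Minimizing Hypersurfaces}
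\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the area-minimizing hypersurfaces of $\C^n$ whose regular part is
foliated by complex hypersurfaces. Singularities are allowed, and no symmetry,
homogeneity or algebraicity is assumed. Each is a hyperplane or a cylinder over
a cone $\{\re N=0\}$, where $N$ is a complex quadric in at least four variables,
a determinant, a Pfaffian, or the exceptional cubic in $27$ variables.
Stability and Euclidean area growth already force this conclusion.
The algebraic step determines all holomorphic functions whose imaginary part
has minimal level sets: their Hessians define Jordan triple systems.
The analytic step continues the complex leaves across the singular set.
It also shows that a stable Levi-flat hypersurface in a real-analytic Hermitian
manifold has a complex analytic singular set and a unique tangent cone at
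every point.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The singularities of area-minimizing hypersurfaces are modeled on minimizing
hypercones, and these have not been classified in any dimension where singular
ones exist. Even the cones with smooth link extend well beyond the isoparametric
list \cite{CuiHsiang,Zhang}. Using Laplacian algebras and subcalibrations,
Cui \cite{Cui} obtained algebraic minimizing cones of every degree, with nested
singular strata. Among them are the zero sets of the real parts of complex
determinants, complex Pfaffians and the complexified exceptional Jordan norm.
Like the Simons cone $\{\re(z_1^2+\dots+z_4^2)=0\}$, these are foliated by complex
hypersurfaces. We prove that this local property characterizes them, together
with the quadrics, among all minimizing hypersurfaces.

Write $\ip xy=\sum x_k\bar y_k$ on $\C^n$. For a holomorphic function $\varphi$,
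let $\varphi''$ be its complex Hessian and define the vector $g=g_\varphi$ by
$d\varphi(x)=\ip xg$. The harmonic function $u=\im\varphi$ has gradient $ig$.
Hence the numerator of the mean curvature of its level sets is
\begin{equation}\label{eq:curvature}
 |\nabla u|^2\Delta u-\nabla^2u(\nabla u,\nabla u)=\im\varphi''(g,g).
\end{equation}
We use the following class of singular hypersurfaces. It contains the regular
part of every area-minimizing boundary.

\begin{definition}[Stable Levi-flat hypersurface]
A \emph{stable hypersurface} in an open set $U\subset\C^n$ is a nonempty two-sided
embedded smooth real hypersurface $M$ of locally finite area which is stationary
in $U$, has nonnegative second variation for variations compactly supported in
$M$, and satisfies
\[
 \cH^{2n-3}(\Sing M)=0,\qquad \Sing M=\overline M\setminus M.
\]
Closures are taken in $U$, and every point near which $\overline M$ is a smooth
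embedded hypersurface is included in $M$. We call $M$ \emph{Levi-flat} if the
distribution $TM\cap iTM$ is integrable. Its leaves are then complex
hypersurfaces.
\end{definition}

\subsection{The global classification}

\begin{maintheorem}[Levi-flat area-minimizing hypersurfaces]\label{main:global}
Let $M$ be a connected stable Levi-flat hypersurface in $\C^n$ with
\[
 \sup_{r>0}\,r^{1-2n}\,\cH^{2n-1}(M\cap B_r)<\infty.
\]
After a translation and a unitary transformation, $\overline M=\{\re N=0\}$,
where $N$ is one of the polynomials in Table~\ref{tab:list} and does not depend
on the remaining coordinates. Conversely, each of these cones is area minimizing.
In particular, the table lists all area-minimizing boundaries in $\C^n$ with
Levi-flat regular part.
\end{maintheorem}

\begin{table}[ht]
\centering\small
\caption{The Levi-flat minimizing cones. Matrix spaces carry the Frobenius metric
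and the exceptional algebra its trace metric. The fourth column gives the complex
codimension of the singular set $\Crit N$.}
\label{tab:list}
\begin{tabular}{@{}llccl@{}}
\toprule
$N$ & Space & Degree & Codim. & Minimizing by\\
\midrule
$z_1$ & $\C$ & $1$ & -- & Hyperplane\\
$z_1^2+\dots+z_d^2$ & $\C^d$, $d\ge4$ & $2$ & $d$ & \cite{BDG}\\
$\det Z$ & $M_m(\C)$, $m\ge3$ & $m$ & $4$ & \cite[Section 14]{Cui}\\
$\operatorname{Pf}Z$ & $\Lambda^2\C^{2m}$, $m\ge3$ & $m$ & $6$ & \cite[Section 13]{Cui}\\
Jordan norm & $\operatorname{Herm}_3(\mathbb O)\otimes\C$ & $3$ & $10$ & \cite[Section 10]{Cui}\\
\bottomrule
\end{tabular}
\end{table}

The converse assertion is due to the authors cited in the table; the
classification is what we prove. Being conical and being algebraic are both
conclusions. So is area minimality: in this class it follows from stability and
the growth bound. The regular part of a minimizing boundary in $\C^n$ is
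connected \cite{BG}. It is Levi-flat if both sides are pseudoconvex. The theorem
therefore also lists the perimeter-minimizing partitions of $\C^n$ into two
domains of holomorphy. In codimension two, a result of a similar kind is the
algebraicity theorem of Edelen, Franco Reyna and Minter \cite{EFM} for entire
minimizing surfaces in $\R^4$.

\subsection{Holomorphic functions with minimal levels}

Bryant \cite{Bryant} classified Levi-flat minimal hypersurfaces in complex
dimension two. In arbitrary dimension, Hoppe and Tkachev \cite{HT} found a reality
condition on a holomorphic function $h$ under which $\{\re h=0\}$ is minimal.
Their examples include determinants and products of solutions in separate
variables. For $\varphi=\log h$, the condition is the vanishing of
\eqref{eq:curvature}. We find all its solutions.

\begin{maintheorem}[Minimal levels and Jordan norms]\label{main:levels}
Let $\varphi$ be holomorphic on a connected open subset of $\C^n$. Then
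$\im\varphi''(g,g)\equiv0$ if and only if there is an orthogonal decomposition
$\C^n=V_0\oplus V_1\oplus\dots\oplus V_s$, $s\ge0$, such that
\begin{equation}\label{eq:solutions}
 \varphi(z)=c+\lambda(z_0)+\sum_{\alpha=1}^sk_\alpha\log N_\alpha(z_\alpha-b_\alpha).
\end{equation}
Here $c\in\C$, $\lambda$ is linear, $k_\alpha\in\R\setminus\{0\}$ and
$b_\alpha\in V_\alpha$. For $\alpha\ge1$, the space $V_\alpha$ is unitarily
identified with the complexification of a simple Euclidean Jordan algebra, and
$N_\alpha$ is its generic norm.
\end{maintheorem}

For instance, if $N$ is a nonlinear entry of Table~\ref{tab:list}, then
$\{\re(e^yN(z))=0\}$ is a Levi-flat minimal hypersurface with singular set
$\Crit N\times\C$. It is not a cone, so a small singular set alone does not give
the conclusion of Theorem~\ref{main:global}.

\subsection{Singular sets and tangent cones}

Tangent cones with smooth link are unique \cite{Simon83}, as are certain
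cylindrical ones \cite{Simon94,Sze}. In smooth metrics the singular set of a
minimizing hypersurface can be fractal \cite{Simon23,Liu}. For Levi-flat
hypersurfaces we obtain a complete local description, which includes the nested
singularities of determinants.

\begin{maintheorem}[Local structure]\label{main:local}
Let $M$ be a stable Levi-flat hypersurface in a complex manifold with a
real-analytic Hermitian metric. Near every $p\in\overline M$ there is a
holomorphic function $f$ with
\[
 \overline M=\{\im f=0\},\qquad \Sing M=\Crit f.
\]
Thus $\Sing M$ is a complex analytic set of complex codimension at least four.
The tangent cone at $p$ is unique, has multiplicity one, and is unitarily
equivalent to one of the cones in Theorem~\ref{main:global}.
\end{maintheorem}

First integrals for singular Levi-flat hypersurfaces were constructed by
Burns and Gong \cite{BurnsGong} and by Cerveau and Lins Neto \cite{CLN}, for sets
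assumed to be real analytic at their singular points. Here that analyticity is
proved. The use of simply connected links and Hartogs extension is in the spirit
of their work and of Malgrange's singular Frobenius theorem \cite{Malgrange}.

\begin{remark}[Scope]
All three theorems rely on the complex structure. They do not settle the
classification of minimizing cones in $\R^8$, nor Cui's conjecture that regular
algebraic minimal cones are isoparametric \cite[Section 1.1]{Cui}. We also do not
classify all local Levi-flat minimal hypersurfaces, since
Theorem~\ref{main:levels} requires every level to be minimal.
\end{remark}

Section~\ref{sec:prelim} collects the geometric and algebraic tools.
Section~\ref{sec:triple} proves Theorem~\ref{main:levels}, and
Section~\ref{sec:cones} applies it to cones. In Section~\ref{sec:leaves} we extend
the leaves across the singular set and deduce Theorem~\ref{main:local}.
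Section~\ref{sec:global} completes the global classification.

\section{Stable Hypersurfaces and Jordan Norms}\label{sec:prelim}

\subsection{Compactness and analytic continuation}

\begin{theorem}[Schoen--Simon \cite{SS}]\label{thm:SS}
The singular set of a stable hypersurface has Hausdorff dimension at most $2n-8$,
and is empty if $n\le3$. Let $M_j$ be stable hypersurfaces with locally uniformly
bounded area in open sets exhausting $\C^n$, for metrics converging smoothly to
the Euclidean one. A subsequence converges as varifolds, and the supports converge
locally in Hausdorff distance. The limiting support is an embedded minimal
hypersurface outside a closed set obeying the same dimension bound. Near a regular
point of multiplicity $m$, the set $\overline{M_j}$ consists for large $j$ of $m$
disjoint smooth graphs, which converge smoothly.
\end{theorem}

In particular, limits of Levi-flat hypersurfaces are Levi-flat on their regular
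parts. Minimal hypersurfaces in real-analytic metrics are real analytic. If they
are Levi-flat, a real-analytic local first integral of the leaves is a CR
function and therefore extends holomorphically. This is Cartan's local
description $M=\{\im f=0\}$, $df\ne0$.

\begin{lemma}[Continuation]\label{lem:continuation}
Let $M\subset U$ be an embedded real-analytic hypersurface with
$\dim_{\cH}\Sing M\le2n-8$. Let $\iota:S\to U$ be a real-analytic immersion of a
connected manifold with $\dim_\R S\ge2n-2$. If $\iota$ maps a nonempty open set
into a component $M_0$ of $M$, then $\iota(S)\subset\overline{M_0}$.
\end{lemma}

\begin{proof}
The closed set $\iota^{-1}(\Sing M)$ has dimension less than $\dim S-1$, so its
complement $S'$ is connected and dense. The points of $S'$ having a neighborhood
mapped into $M_0$ form an open set. This set is also closed in $S'$, by the
identity principle applied to a local analytic equation of $M$.
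\end{proof}

\begin{lemma}[Smooth nodal sets]\label{lem:nodal}
Let $u\not\equiv0$ be harmonic near $q$, with $u(q)=0$. If $\{u=0\}$ is contained
in a smooth hypersurface $S$ near $q$, then $\{u=0\}=S$ near $q$ and $du(q)\ne0$.
\end{lemma}

\begin{proof}
The function $u$ has a fixed sign on each local side of $S$. By the maximum
principle these signs are opposite. Thus $u$ vanishes on $S$, and the Hopf lemma
applies.
\end{proof}

\subsection{Jordan algebras and their cones}

The facts in this paragraph are contained in \cite{FK}. Let $J$ be a simple
Euclidean Jordan algebra of rank $e$, with generic norm $N_J$ and quadratic
representation $P$. Extend $(x,y)=\tr(xy)$ bilinearly to $J_\C$ and put
$\ip xy=(x,\bar y)$. At an invertible element $z$,
\begin{equation}\label{eq:jordan}
 d(\log N_J)_z(v)=(z^{-1},v),\qquad d(z^{-1})(v)=-P(z)^{-1}v=-P(z^{-1})v.
\end{equation}
Every element of $J$ has the form $\sum\lambda_ic_i$ for a Jordan frame
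$c_1,\dots,c_e$, and its norm is $\prod\lambda_i$. The polynomial $N_J$ is
irreducible over $\C$. Up to constant factors and unitary equivalence, the norms
are those of Table~\ref{tab:list} and the determinants of complex symmetric
matrices of order at least two. For the latter, the critical set has complex
codimension three.

A \emph{Jordan norm on $\C^n$} is a nonzero complex multiple of $N_J\circ\pi$,
where $\pi$ is the orthogonal projection onto a subspace unitarily identified with
$J_\C$. For such $N$ put $Z_N=\{\re N=0\}$. The fiber $\{N=1\}$ is connected,
because $N$ is homogeneous and irreducible. The sets $\{\pm N\in i\R_{>0}\}$ are
therefore connected, and both accumulate at every smooth point of $\{N=0\}$.
Hence $Z_N\setminus\Crit N$ is a connected real-analytic hypersurface, dense in
$Z_N$.

A \emph{Hermitian Jordan triple} is a complex vector space with a product
$\{x,u,y\}$, bilinear and symmetric in $x,y$ and antilinear in $u$, such that the
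operators $(x\square u)y=\{x,u,y\}$ satisfy
\begin{equation}\label{eq:triple}
 [a\square b,\,x\square u]=\{a,b,x\}\square u-x\square\{b,a,u\}.
\end{equation}
It is \emph{positive} if the form $\tr(x\square u)$ is positive definite. We use
two standard results \cite{Loos}. First, if $\{c,c,c\}=c$, then the eigenvalues of
$c\square c$ lie in $\{0,\frac12,1\}$. Second, suppose that a simple positive triple
contains an element $g$ for which $x\mapsto\{g,x,g\}$ is invertible. Then it is
isomorphic to some $J_\C$, with $\{g,x,g\}=P(g)\bar x$, and $\tr(x\square u)$ is a
positive multiple of $(x,\bar u)$.

\section{Minimal Levels and Jordan Triple Closure}\label{sec:triple}

Suppose that $\varphi''(g,g)$ is real on a ball. The function
$\varphi''_z(g(w),g(w))$ is holomorphic in $z$ and antiholomorphic in $w$, and such
a function is determined by its values on the diagonal. Therefore
\begin{equation}\label{eq:polar}
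 \varphi''_z\bigl(g(w),g(w)\bigr)=\overline{\varphi''_w\bigl(g(z),g(z)\bigr)}.
\end{equation}
For fixed $w$, the right side is a quadratic form in
$a(z)=(\partial_k\varphi(z))_k=\overline{g(z)}$. We shall turn this into a closed
system for $g$.

\subsection{Removing the degenerate directions}

\begin{lemma}[The gradient image is affine]\label{lem:affine}
On a smaller ball there is an orthogonal splitting $\C^n=V_0\oplus V$ such that
$\varphi$ is the sum of a linear function on $V_0$ and a function $\psi$ on $V$ with
nondegenerate Hessian. The function $\psi$ also satisfies \eqref{eq:polar}.
\end{lemma}

\begin{proof}
Shrink the ball so that the symmetric matrix $B=\varphi''$ has constant rank and the
image of $a$ is a submanifold $\Gamma$. Its tangent space at $a(z)$ is the range of
$B(z)$. Let $\chi$ be a holomorphic function vanishing on $\Gamma$, and let
$v=(\partial_k\chi(a(z)))_k$. Differentiating $\chi\circ a=0$ twice gives
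\[
 B(z)v=0,\qquad \varphi'''_z(v,x,x)+\chi''_{a(z)}\bigl(B(z)x,B(z)x\bigr)=0 .
\]
Thus $v$ is tangent to a fiber of $a$. By \eqref{eq:polar}, the function
$\varphi''_z(g(w),g(w))$ is constant as $z$ moves in such a fiber. Taking $x=g(w)$,
we find that $\chi''_{a(z)}$ vanishes on all vectors $B(z)g(w)$.

At $w=z$, the differential of $w\mapsto B(z)g(w)$ has the range of
$B\bar B=BB^*$, which is the range of $B$. These vectors therefore fill an open
subset of $T_{a(z)}\Gamma$. So $\chi''$ vanishes on $T\Gamma$ for every $\chi$, and
$\Gamma$ is an open subset of an affine subspace. Hence $V_0=\ker B$ is constant.
The derivatives of $\varphi$ along $V_0$ are constant, which gives the splitting.
The linear summand does not enter \eqref{eq:polar}.
\end{proof}

\subsection{The closure tensor}

From now on $g=g_\psi$. Its image is open in $V$, so the tensors $g(w)\otimes g(w)$
span $\operatorname{Sym}^2V$. By \eqref{eq:polar}, every entry of $\psi''_z$ is a
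quadratic form in $\overline{g(z)}$ with constant coefficients. We write
\begin{equation}\label{eq:closure}
 \psi''(x,y)=-\Lambda(x,y;g,g),
\end{equation}
where $\Lambda$ is symmetric and bilinear in its first pair of arguments, and
symmetric and antilinear in each argument of the second pair. Substituting in
\eqref{eq:polar} gives
\begin{equation}\label{eq:hermitian}
 \Lambda(x,y;u,v)=\overline{\Lambda(u,v;x,y)}.
\end{equation}
Define $\ip{\{x,u,y\}}v=\Lambda(x,y;u,v)$. Then $(x\square u)^*=u\square x$, and
\eqref{eq:closure} becomes
\begin{equation}\label{eq:riccati}
 dg(x)=-\{g,x,g\}.
\end{equation}

\begin{lemma}[The Jordan identity]
This product satisfies \eqref{eq:triple}.
\end{lemma}

\begin{proof}
Fix a unitary basis $(e_k)$ and vectors $x_1,x_2,x_3,u_1,u_2,u_3$. Set
\[
 \tau_{ij}(x;u)=\sum_k\Lambda(x_{i'},x_{i''};u_j,e_k)\,
                        \Lambda(e_k,x_i;u_{j'},u_{j''}),
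\]
where $\{i,i',i''\}=\{j,j',j''\}=\{1,2,3\}$. Differentiating \eqref{eq:closure}
and using it once more gives
\[
 \psi'''(x_1,x_2,x_3)=2\tau_{ij}(x;g,g,g)\qquad\text{for every }i,j.
\]
Since $g$ ranges over an open set, we may polarize in $g$. It follows that the
three row sums of $(\tau_{ij})$ agree. By \eqref{eq:hermitian},
$\overline{\tau_{ij}(x;u)}=\tau_{ji}(u;x)$, so the three column sums agree as well.
Every row sum then equals every column sum, and in particular
$\tau_{21}+\tau_{31}=\tau_{12}+\tau_{13}$. With $T=x_1\square u_1$, this reads
\begin{multline*}
 \Lambda(x_2,Tx_3;u_2,u_3)+\Lambda(Tx_2,x_3;u_2,u_3)\\
 =\Lambda(x_2,x_3;u_2,T^*u_3)+\Lambda(x_2,x_3;T^*u_2,u_3).
\end{multline*}
This is \eqref{eq:triple} for $T$ and $x_2\square u_2$, applied to $x_3$ and paired
with $u_3$.
\end{proof}

\subsection{Integration of the closure equation}

\begin{proof}[Proof of Theorem~\ref{main:levels}]
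The family of operators $x\square u$ is closed under adjoints. Decompose $V$
orthogonally into irreducible invariant subspaces $V_\alpha$. If $x,y$ lie in
different summands, then $\{x,u,y\}$ lies in both and so vanishes. Together with
\eqref{eq:hermitian} and invariance, this shows that $\Lambda$ is the direct sum of
its restrictions to the $V_\alpha$. By \eqref{eq:riccati} and the nondegeneracy of
$\psi''$, the map $x\mapsto\{g_\alpha,x,g_\alpha\}$ is invertible on $V_\alpha$.
In particular, no restriction of $\Lambda$ is zero.

Work on one summand and write $\tr(x\square u)=\ip{\rho x}u$. Taking the trace of
\eqref{eq:triple} shows that $\rho$ commutes with every $a\square b$. By Schur's
lemma it is a real scalar. Maximizing $|\Lambda(x,x;x,x)|$ on the unit sphere gives
a unit vector $c$ with $\{c,c,c\}=\mu c$, where $\mu\in\R\setminus\{0\}$. The
eigenvalues of $\mu^{-1}c\square c$ lie in $\{0,\frac12,1\}$ and include $1$.
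Hence $\rho\ne0$.

After a possible change of sign, the product is therefore that of a simple
positive triple. By the second result recalled in Section~\ref{sec:prelim}, and
after rescaling the isomorphism, we can identify $V_\alpha$ unitarily with some
$J_\C$ so that
\[
 \{g,x,g\}=k_\alpha^{-1}P(g)\bar x,\qquad k_\alpha\in\R\setminus\{0\}.
\]
The function $h=\bar g_\alpha$ is holomorphic and takes invertible values.
Equations \eqref{eq:riccati} and \eqref{eq:jordan} give
$d(h^{-1})=k_\alpha^{-1}dz_\alpha$, so $h=k_\alpha(z_\alpha-b_\alpha)^{-1}$.
The $V_\alpha$-component of $d\psi$ is $(h,dz_\alpha)$, which equals
$k_\alpha\,d\log N_\alpha(z_\alpha-b_\alpha)$. This proves \eqref{eq:solutions} on
a ball, and analytic continuation proves it on the whole domain.

Conversely, \eqref{eq:jordan} shows that each logarithm in \eqref{eq:solutions}
satisfies \eqref{eq:closure} with a tensor obeying \eqref{eq:hermitian}. Hence
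$\varphi''(g,g)$ is real.
\end{proof}

\section{Levi-Flat Minimal Hypercones}\label{sec:cones}

For a cone, complex dilations produce the family of minimal levels needed in
Theorem~\ref{main:levels}. Stability is used here only through the size of the
singular set.

\begin{proposition}[Classification of cones]\label{prop:cones}
Let $C\subset\C^n$ be a nonempty embedded Levi-flat minimal hypersurface invariant
under positive dilations. Suppose that $\dim_{\cH}\Sing C\le2n-8$, with
$\Sing C=\varnothing$ if $n\le3$. Then $\overline C=Z_N$ for a Jordan norm $N$ that
is either linear or has a critical set of complex codimension at least four.
\end{proposition}

\begin{proof}
If $n\le3$, the cone is smooth at its vertex and is a hyperplane. Assume $n\ge4$
and let $C_0$ be a component of $C$.

\emph{Step 1: the field $iz$ is not everywhere tangent to $C_0$.}
Suppose that it is. For small $\theta$, the hypersurface $e^{i\theta}C_0$ shares an
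open piece with $C_0$. By Lemma~\ref{lem:continuation}, $X=\overline{C_0}$ is
invariant under $\C^*$. The points near which $X$ is not a real-analytic Levi-flat
hypersurface form a closed $\C^*$-invariant subset of $\Sing C$. Its image in
$\C P^{n-1}$ has dimension at most $2n-10$, hence codimension at least eight.

Almost every projective $3$-plane misses this image and is transverse to the rest
of the projectivization of $X$. An open set of $3$-planes meets that
projectivization. One of them therefore cuts out a nonempty compact real-analytic
Levi-flat hypersurface of $\C P^3$. This contradicts the theorem of Lins Neto
\cite{LN} that $\C P^k$ contains no such hypersurface for $k\ge3$.

\emph{Step 2: the local equation.}
Choose $p\in C_0$ with $ip\notin T_pC_0$. The leaf $L$ through $p$ is transverse to
$\C p$. Thus $\varphi(e^\zeta l)=\zeta$, for $l\in L$ and small $\zeta$, defines a
holomorphic function near $p$. The level $\{\im\varphi=\theta\}$ is a piece of
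$e^{i\theta}C_0$ and is minimal. By \eqref{eq:curvature}, $\varphi$ has the form
\eqref{eq:solutions}. Moreover $d\varphi_z(z)=1$. Writing $e_\alpha=\deg N_\alpha$,
this says
\[
 \lambda(z_0)+\sum_\alpha k_\alpha
 \Bigl(e_\alpha+\bigl((z_\alpha-b_\alpha)^{-1},b_\alpha\bigr)\Bigr)=1.
\]
Separating variables and using homogeneity gives $\lambda=0$, $b_\alpha=0$ and
$s\ge1$. Hence $C_0$ contains an open piece of a level of
$\sum k_\alpha\arg N_\alpha$.

\emph{Step 3: there is only one factor.}
For a suitable constant $\theta_0$, this piece extends to the immersion
\[
 z_\alpha=e^{\zeta_\alpha/e_\alpha}u_\alpha,\qquad N_\alpha(u_\alpha)=1,\qquad
 \sum_\alpha k_\alpha\im\zeta_\alpha=\theta_0,\qquad z_0\in V_0,
\]
whose domain is connected. By Lemma~\ref{lem:continuation}, its image lies in
$\overline{C_0}$. Since $N_1$ is an open map, each of its zeros is a limit of points
where $\arg N_1$ has any prescribed value. Thus $\overline{C_0}$ contains
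$\{N_1=0\}$. If $s\ge2$, it contains $\{N_2=0\}$ as well. These two complex
hypersurfaces meet transversely along a set of real dimension $2n-4$. At such a
point their tangent spaces span $\C^n$, so the point lies in $\Sing C$. This
contradicts the dimension bound. Hence $s=1$.

\emph{Step 4: conclusion.}
Now $C_0$ shares an open piece with some $Z_N$. Lemma~\ref{lem:continuation} gives
$Z_N\subset\overline{C_0}$, and analyticity of $\re N$ on $C_0$ gives equality.
Lemma~\ref{lem:nodal} shows that $\Crit N\subset\Sing C$, which proves the
codimension bound. A second component would have closure $Z_{N'}$. Then
$\{N=N'=0\}$, of real dimension at least $2n-4$, would lie in $\Sing C$. So $C$ is
connected.
\end{proof}

The codimension bound excludes the symmetric determinants. The phase of $N$ can be
absorbed by $z\mapsto e^{i\theta}z$. The remaining cones are thus exactly those of
Table~\ref{tab:list}.

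\section{Complex Leaves across the Singular Set}\label{sec:leaves}

\subsection{A simply connected shell}

Let $N$ be a Jordan norm of degree $e\ge2$ whose critical set has complex
codimension at least four. By Bertini's theorem there is a four-dimensional
subspace $\Pi$ on which $N$ has an isolated critical point. Choose linear
coordinates
\[
 z=(\zeta,x,y)\in\C\times\C^3\times\C^{n-4},\qquad \Pi=\{y=0\},\qquad N(1,0,0)=1.
\]
They need not be unitary. The polynomial $N$ is monic of degree $e$ in $\zeta$.
For $\delta>0$ put
\begin{gather*}
 D=\{|x|<2,\ |y|<\delta\},\qquad A=D\cap\{|x|>1\},\\
 Y=\{N=0,\ \tfrac12\le|x|\le3,\ |y|\le2\delta\}.
\end{gather*}
By homogeneity, $|x|$ is a submersion on $\{N|_\Pi=0\}\setminus\{0\}$. So for small
$\delta$, the compact set $Y$ avoids $\Crit N$ and is diffeomorphic to the product
of a ball, an interval and the link of $N|_\Pi$. The link of an isolated
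hypersurface singularity in $\C^4$ is connected and simply connected
\cite[Theorem 5.2]{Milnor}. The same is then true of $Y$. We fix such a $\delta$.

By Hartogs' theorem, holomorphic functions on $A$ extend to $D$ with the same
bounds. A function with no zeros on $A$ has none on $D$, since its reciprocal
extends too.

\begin{proposition}[Extension of the leaves]\label{prop:leaves}
Let $M_j$ be stable Levi-flat hypersurfaces as in Theorem~\ref{thm:SS}, for
real-analytic Hermitian metrics, converging to $Z_N$ with multiplicity $m$.
There are $r,\tau>0$ such that, for all large $j$, there are monic polynomials
$W^\sigma_{j,t}$ of degree $e$ in $\zeta$, for $1\le\sigma\le m$ and
$t\in[-\tau,\tau]$, with coefficients holomorphic on $D$ and with the following
properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The coefficients of $W^\sigma_{j,t}-(N-it)$ tend to zero locally uniformly on
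$D$, uniformly in $t$.
\item Each $W^\sigma_{j,t}$ is irreducible. For fixed $j$, their zero sets in
$\C\times D$ are pairwise disjoint and contained in $\overline{M_j}$.
\item These zero sets cover $\overline{M_j}\cap B_r$. Near each point of this set,
$\overline{M_j}=\{\im f=0\}$ for a holomorphic function $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: closed leaves over the shell.}
For small $\tau$, identify the part of $Z_N$ near $Y$ with $Y\times[-2\tau,2\tau]$,
the second coordinate being $\im N$. The leaves are the horizontal slices. For
large $j$, the hypersurface $M_j$ consists there of $m$ graphs. On each graph the
Levi foliation converges smoothly to the horizontal one. Fix one graph and omit
$\sigma$ from the notation.

We apply Reeb's stability argument. Since $Y$ is compact and simply connected,
every point is joined to a base point by a path of bounded length. Any two such
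paths with the same endpoint are homotopic through paths of uniformly bounded
length. For large $j$, the lifts of all these paths to the leaves stay uniformly
close to the horizontal lifts. They are therefore defined, and their endpoints do
not depend on the path. Thus the leaves starting at heights slightly beyond
$[-\tau,\tau]$ or within it are graphs over $Y$.

Intersect our sheet of $M_j$ with a fixed complex line transverse to $\{N=0\}$ at
an interior base point of $Y$. Parametrize the resulting real-analytic arc by
$t=\im N$, and let $Y_{j,t}$ be the graph through its point of parameter $t$.
Then $Y_{j,t}$ converges smoothly to $\{N=it\}$, uniformly for $|t|\le\tau$. The
function $t$ is a real-analytic first integral with nonzero differential. It
extends to a holomorphic submersion $F_j$ near the union of the $Y_{j,t}$.

\emph{Step 2: Weierstrass polynomials.}
The boundary of $Y_{j,t}$ projects outside $\overline A$. Hence
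$Y_{j,t}\cap(\C\times A)$ is a closed bounded complex hypersurface of
$\C\times A$. It is a small perturbation of $Y\cap(\C\times A)$ and is transverse to
the boundary faces, provided $\tau$ is small. It is therefore connected, and it is
an $e$-sheeted branched cover of $A$. Let $W_{j,t}$ be its monic defining
polynomial. The same construction applies to $\{F_j=t\}$ for complex $t$ near
$[-\tau,\tau]$, so the coefficients are also holomorphic in $t$. They extend to $D$
by Hartogs' theorem. Smooth convergence over $A$ and the maximum principle
give (i).

Write $L_t=\{W_{j,t}=0\}\subset\C\times D$. A factorization of $W_{j,t}$ would split
the connected smooth reduced hypersurface over $A$. So $W_{j,t}$ is irreducible and
the smooth part of $L_t$ is connected. Lemma~\ref{lem:continuation} gives
$L_t\subset\overline{M_j}$.

If a holomorphic function on $\C\times D$ has no zeros on $L_t$ over $A$, it has
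none on $L_t$. Indeed, the product of its values over the $e$ roots of $W_{j,t}$ is
holomorphic on $D$ and has no zeros on $A$. Applied to any other polynomial in our
$m$ families, this proves disjointness and completes (ii). Over $A$ we have
$W_{j,t}=(\text{unit})\cdot(F_j-t)$ near $L_t$. The same principle therefore gives
\begin{equation}\label{eq:nonzero}
 \partial_tW_{j,t}\ne0\quad\text{on }L_t.
\end{equation}

\emph{Step 3: the local equation.}
Choose $r$ so that $\overline{B_{3r}}\subset\C\times D$ and $|N|<\tau/2$ on
$\Omega=B_{3r}$. Let $K_j^\sigma$ be the union of the zero sets in the
$\sigma$-th family. These $m$ sets are closed in $\C\times D$ and disjoint. By (i),
the leaves with $t=\pm\tau$ miss $\Omega$ for large $j$.

Let $q\in L_{t_0}\cap\Omega$. By disjointness and compactness of the parameter
interval, a leaf of the same family that passes near $q$ has parameter near $t_0$.
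By \eqref{eq:nonzero}, the equation $W_{j,t}(z)=0$ has a unique holomorphic
solution $t=f(z)$ near $(q,t_0)$. Hence $K_j^\sigma=\{\im f=0\}$ near $q$.
Lemma~\ref{lem:nodal} now shows that $K_j^\sigma\cap M_j\cap\Omega$ is both open
and closed in $M_j\cap\Omega$.

\emph{Step 4: nothing is left over.}
Put $M_j'=(M_j\cap\Omega)\setminus\bigcup_\sigma K_j^\sigma$. It is a union of
components of $M_j\cap\Omega$. Since $\cH^{2n-2}(\Sing M_j)=0$ and area ratios are
bounded, the usual cutoff argument shows that $M_j'$ is stationary in $\Omega$.

Let $q\in(Z_N\setminus\Crit N)\cap\Omega$. In a fixed small neighborhood of $q$, the
set $\overline{M_j}$ consists of $m$ connected graphs. By (i) and Hurwitz's theorem,
every $K_j^\sigma$ meets this neighborhood for large $j$, and so contains one of
the graphs. The $m$ disjoint sets $K_j^\sigma$ thus exhaust the graphs.

It follows that $M_j'\cap\overline{B_{2r}}$ eventually lies in any given
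neighborhood of $\Crit N$. Varifold convergence then shows that its area tends to
zero. If $M_j'$ met $B_r$, the monotonicity formula would bound this area below by
a fixed multiple of $r^{2n-1}$. Hence $M_j'\cap B_r=\varnothing$ for large $j$.
Taking closures and using Step~3 proves (iii).
\end{proof}

\subsection{Analyticity and uniqueness of tangent cones}

\begin{proof}[Proof of Theorem~\ref{main:local}]
Take holomorphic coordinates centered at $p$ in which the metric is standard at
the origin. By monotonicity and Theorem~\ref{thm:SS}, a sequence of blow-ups
converges to a cone. Proposition~\ref{prop:cones} identifies its support as some
$Z_N$. The multiplicity is constant because the regular part is connected.

If $N$ is linear, Theorem~\ref{thm:SS} shows that $p$ is regular, and Cartan's
description applies. Otherwise Proposition~\ref{prop:leaves}(iii), for one large
$j$, gives $\overline M=\{\im f=0\}$ near $p$. We may assume $f(p)=0$. Near $p$ we
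have $\Crit f\subset\{f=0\}$, so Lemma~\ref{lem:nodal} gives $\Sing M=\Crit f$. The
codimension bound is that of Theorem~\ref{thm:SS}.

Let $f_d$ be the first nonzero homogeneous Taylor term of $f$ at $p$. The harmonic
functions $s^{-d}\im f(sz)$ converge to $\im f_d$ as $s\downarrow0$, and $\im f_d$
changes sign near each of its zeros. So all blow-ups converge to $\{\im f_d=0\}$.
The convergence is smooth with multiplicity one wherever $df_d\ne0$. Thus the
tangent cone is unique, has multiplicity one, and equals $Z_N$.
\end{proof}

\section{Algebraicity and Global Rigidity}\label{sec:global}

\subsection{The leaves are fibers of one polynomial}

Let $M$ satisfy the hypotheses of Theorem~\ref{main:global}. By monotonicity,
Theorem~\ref{thm:SS} and Proposition~\ref{prop:cones}, there are radii
$R_j\uparrow\infty$ for which $M_j=R_j^{-1}M$ converges to a multiple of some $Z_N$.
If $N$ is linear, smooth convergence near the origin forces the second fundamental
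form of $M$ to vanish, and $M$ is a hyperplane. Assume therefore that
$e=\deg N\ge2$.

\begin{lemma}[A polynomial first integral]\label{lem:polynomial}
There is a polynomial $f$, whose leading form is a multiple of $N$, such that $M$
shares an open piece with $\{\im f=0,\ df\ne0\}$.
\end{lemma}

\begin{proof}
\emph{Step 1: each leaf is algebraic.}
Fix $p\in M$. For large $j$, Proposition~\ref{prop:leaves} provides a leaf through
$p/R_j$. Rescaling gives an irreducible monic polynomial $W_{p,j}$ in $\zeta$, with
coefficients on $R_jD$, whose zero set contains $p$ and lies in $\overline M$.
A complex hypersurface inside $M$ is tangent to $TM\cap iTM$. Near $p$, this zero
set is therefore the local leaf through $p$.

For $j<j'$, the two zero sets share this local leaf. By irreducibility, $W_{p,j}$
divides $W_{p,j'}$ over $R_jD$. Both are monic of degree $e$, so they agree. We obtain
$W_p=\zeta^e+\sum_ka_k\zeta^{e-k}$ with entire coefficients. By (i), the functions
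$R_j^{-k}a_k(R_j\,\cdot)$ are bounded near the origin. Cauchy's estimates show that
$a_k$ is a polynomial of degree at most $k$. By (i) again, the leading form of $W_p$
is $N$.

\emph{Step 2: the polynomials differ by constants.}
By (ii), for $p,p'\in M$ either $W_p=W_{p'}$ or their zero sets in $\C^n$ are
disjoint. Suppose that $h=W_{p'}-W_p$ has positive degree. This degree is less than
$e$, so the leading form of $h$ is coprime to the irreducible polynomial $N$. The
projective closures of $\{W_p=0\}$ and $\{h=0\}$ meet in dimension $n-2$, but only
in dimension $n-3$ at infinity. They therefore meet in $\C^n$, which contradicts
disjointness. So $h$ is constant.

Fix $f=W_p$. Every leaf lies in a fiber of $f$. Near a point of $M$ where $df\ne0$,
it follows that $M=\{f\in\gamma\}$ for a real-analytic arc $\gamma\subset\C$.

\emph{Step 3: the arc is straight.}
Parametrize $\gamma$ by arclength, with $\gamma''=i\kappa\gamma'$, and extend it
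holomorphically. Applying \eqref{eq:curvature} to $\gamma^{-1}\circ f$ gives
\[
 \im\bigl(\gamma'(s)f''(g_f,g_f)\bigr)=\kappa(s)\,|g_f|^4
\]
on an open part of the fiber $\{f=\gamma(s)\}$. This fiber is irreducible, so the
identity holds on all of it. Let $z$ tend to infinity in the fiber, with $z/|z|$
approaching a smooth point of $\{N=0\}$. The left side is $O(|z|^{3e-4})$, whereas
$|g_f|^4$ is comparable to $|z|^{4e-4}$. Hence $\kappa=0$. Composing $f$ with an
affine function of $\C$ moves $\gamma$ to the real axis.
\end{proof}

\subsection{Eliminating the lower-order terms}

After a unitary transformation and a positive rescaling of $f$, we may assume that
$\C^n=J_\C\oplus\C^k$ and that the leading form of $f$ is $N=N_J$. Let $\nabla$
denote the gradient for the complex bilinear extension of the metric of
$J\oplus\R^k$. Put $f^*(w)=\overline{f(\bar w)}$, so that $N^*=N$. Inverses below
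refer to the component in $J_\C$.

\begin{proposition}[Polynomial rigidity]\label{prop:rigidity}
If an open piece of $\{\im f=0,\ df\ne0\}$ is minimal, then $f(z)=N(z-b)+c$ for some
$b\in J_\C$ and $c\in\R$.
\end{proposition}

\begin{proof}
\emph{Step 1: polarization.}
For polynomials $F,G$, set
\[
 \Phi(F,G)(z,w)=F''_z\bigl(\nabla G(w),\nabla G(w)\bigr)
               -G''_w\bigl(\nabla F(z),\nabla F(z)\bigr).
\]
By \eqref{eq:curvature}, $\Phi(f,f^*)(z,\bar z)=0$ on the minimal piece. These points
$(z,\bar z)$ form a maximally real submanifold of $\{f(z)=f^*(w)\}$. The singular
set of $\{N(z)=N(w)\}$ has codimension greater than two in $\C^{2n}$, so
$N(z)-N(w)$ is irreducible. Hence so is $f(z)-f^*(w)$, and $\Phi(f,f^*)$ vanishes on
its whole zero set. For the leading form, \eqref{eq:jordan} gives
\begin{gather}
 \Phi(N,N)=N(z)N(w)\bigl(N(w)-N(z)\bigr)\Theta(z,w),\label{eq:leading}\\
 \Theta(z,w)=(z^{-1},w^{-1})^2-\bigl(P(z^{-1})w^{-1},w^{-1}\bigr)=\Theta(w,z).\notag
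\end{gather}

\emph{Step 2: the first lower-order term.}
Suppose that $f\ne N$. Let $h$ be the highest nonzero homogeneous part of $f-N$,
and write its degree as $e-\ell$, with $1\le\ell\le e$. Put
\[
 F_\varepsilon(z)=\varepsilon^ef(z/\varepsilon),\qquad
 G_\varepsilon(w)=\varepsilon^ef^*(w/\varepsilon).
\]
If $\omega^e=1$, the two terms of $\Phi(F_\varepsilon,G_{\omega\varepsilon})$ scale by
the same factor. So this polynomial vanishes on
$\{F_\varepsilon(z)=G_{\omega\varepsilon}(w)\}$.

Fix $z,w$ with $N(z)=N(w)\ne0$. Solve
$F_\varepsilon(z_\varepsilon)=G_{\omega\varepsilon}(w)$ with
$z_\varepsilon=z+O(\varepsilon^\ell)$. Then
\[
 N(w)-N(z_\varepsilon)=\varepsilon^\ell\bigl(h(z)-\omega^\ell h^*(w)\bigr)
 +O(\varepsilon^{\ell+1}).
\]
By \eqref{eq:leading}, the coefficient of $\varepsilon^\ell$ in
$\Phi(F_\varepsilon,G_{\omega\varepsilon})(z_\varepsilon,w)=0$ gives
$\cE h(z,w)=\omega^\ell\,\cE h^*(w,z)$, where
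\[
 \cE h(z,w)=h''_z\bigl(\nabla N(w),\nabla N(w)\bigr)
 -2N''_w\bigl(\nabla N(z),\nabla h(z)\bigr)+N(z)^2\,\Theta(z,w)\,h(z).
\]
If $\ell=e$, then $h$ is constant. Since $\Theta\not\equiv0$, the equation says that
$h$ is real. If $\ell<e$, then $\omega^\ell$ takes at least two values, and hence
\begin{equation}\label{eq:linearized}
 \cE h(z,w)=0\qquad\text{whenever }N(z)=N(w)\ne0.
\end{equation}

\emph{Step 3: restriction to a Jordan frame.}
Assume $\ell<e$. Take $z=\sum\lambda_ic_i+y$, with $y\in\C^k$, and
$w=\sum\mu_ic_i$, where $\prod\lambda_i=\prod\mu_i\ne0$. Put $\eta(\lambda,y)=h(z)$
and let subscripts denote derivatives in $\lambda$. Dividing \eqref{eq:linearized}
by $N(z)^2$ gives
\[
 \sum_{i,j}\frac{\eta_{ij}}{\mu_i\mu_j}
 -2\sum_{i\ne j}\frac{\eta_j}{\lambda_i\mu_i\mu_j}
 +\sum_{i\ne j}\frac{\eta}{\lambda_i\lambda_j\mu_i\mu_j}=0.
\]
This is homogeneous in $\mu$, so it holds for all $\mu\in(\C^*)^e$. Comparing
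coefficients,
\[
 \eta_{ii}=0,\qquad
 (\lambda_i\partial_i-1)(\lambda_j\partial_j-1)\eta=0\quad(i\ne j).
\]
Thus every monomial of $\eta$ is square-free in $\lambda$ and omits at most one
$\lambda_i$. Its degree in $\lambda$ is at least $e-1$. The real spans of Jordan
frames cover $J$, and $h\ne0$ has degree $e-\ell$. Hence $\ell=1$, the polynomial
$h$ is independent of $y$, and on every frame
\[
 \eta=\sum_i\beta_i\prod_{j\ne i}\lambda_j,\qquad \beta_i=h(1-c_i).
\]

\emph{Step 4: this term is a translation.}
The rational function
\[
 \beta(z)=N(z)h(z^{-1})=h(\nabla N(z))\,N(z)^{2-e}
\]
is homogeneous of degree one and equals $\sum\beta_i\lambda_i$ on each frame. The
$\beta_i$ are uniformly bounded, so $|\beta(z)|\le C|z|$ on the invertible elements
of $J$. The irreducible polynomial $N$ changes sign on $J$, so its real zeros are
Zariski dense in $\{N=0\}$. Boundedness then excludes a pole along $\{N=0\}$. Thus
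$\beta$ is a polynomial, and $\beta(z)=(v,z)$ for some $v\in J_\C$. By
\eqref{eq:jordan},
\[
 h(z)=N(z)\beta(z^{-1})=\partial_vN(z).
\]
Replacing $f(z)$ by $f(z-v)$ preserves the hypotheses and removes the term of degree
$e-1$. Steps~2 and~3, applied to the new polynomial, show that it differs from $N$
by a real constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:global}]
The hyperplane case was treated at the start of this section. In the remaining
case, Lemma~\ref{lem:polynomial} and Proposition~\ref{prop:rigidity} show that $M$
shares an open piece with $\{\im N(z-b)=0\}$. Translate by $-b$ and multiply the
coordinates by a unit complex number, so that this set becomes $Z_N$. Since $M$ is
connected and real analytic, $M\subset Z_N$. Since $Z_N\setminus\Crit N$ is
connected and dense, Lemma~\ref{lem:continuation} gives $Z_N\subset\overline M$.
By Proposition~\ref{prop:cones}, $N$ belongs to Table~\ref{tab:list}.

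Conversely, these cones are Levi-flat. They minimize area by the results cited in
the table, and products with Euclidean spaces preserve this property. Finally, an
area-minimizing boundary in $\C^n$ has Euclidean area growth and a connected stable
regular part \cite{BG}. So the first assertion applies to it whenever that regular
part is Levi-flat.
\end{proof}

\end{document}
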